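\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sbar}{\overline{\mathcal{S}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Gaussian maps, nodal degenerations and the dimension of spin loci}
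\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A spin curve is a pair $(C,L)$ consisting of a smooth complex curve and a
square root $L$ of its canonical bundle. Spin curves of genus $g$ form a stack
$\cS_g$ with a finite \'etale map $\pi:\cS_g\to\cM_g$. We study the loci
$$\cS_g^r=\{(C,L)\in\cS_g:\ h^0(L)\geq r+1,\ \ h^0(L)\equiv r+1 \bmod 2\},$$
which are non-empty exactly when $g\geq 2r+1$. By a theorem of Harris \cite{H},
no component of $\cS_g^r$ has codimension larger than $\binom{r+1}{2}$.

Farkas \cite[Theorem 1.1]{F} showed that some component attains this bound when
$r\leq 11$, $r\neq 10$ and $g\geq g(r)$. He conjectured the same for all $r$ and
$g\geq\binom{r+2}{2}$. Benzo proved the conjecture in \cite{B1} and extended
the range to $g\geq\lfloor (r^2+10r+1)/4\rfloor$ in \cite{B2}. These results
construct one component and do not control the others, so they do not give the
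dimension of $\cS_g^r$. Teixidor \cite{T} found this dimension for $r\leq 4$,
and proved in general that the codimension is at least $2r-1$.

We show that, in a range of genera which is again quadratic in $r$, the
component of Farkas and Benzo is the whole locus.

\begin{theorem}\label{main}
Let $r\geq 1$.
\begin{enumerate}
\item If $g\geq\frac{17}{4}\binom{r+1}{2}$, then every component of $\cS_g^r$
has codimension $\binom{r+1}{2}$ in $\cS_g$.
\item If $g\geq\frac{55}{12}\binom{r+1}{2}+2r+4$, then $\cS_g^r$ is irreducible,
normal and Cohen--Macaulay. For $r\geq 3$ its general point is a smooth
half-canonical curve in $\PP^r$.
\end{enumerate}
\end{theorem}

The order of growth of these bounds cannot be improved. Hyperelliptic curves
give a subvariety of $\cS_g^r$ of codimension $g-2$ in $\cS_g$, so the
conclusion of (1) fails whenever $2r+1\leq g\leq\binom{r+1}{2}+1$.

Part (1) comes from a statement about arbitrary subvarieties of $\cS_g$. A
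subvariety is always closed and irreducible.

\begin{theorem}\label{dim}
Let $Y\subset\cS_g$ be a subvariety of codimension $c\leq 4g/17$. Then
$\binom{h^0(L)}{2}\leq c$ for a general point $(C,L)\in Y$.
\end{theorem}

Together with Harris' bound and the hyperelliptic example, this gives the
codimension of $\cS_g^r$ up to an absolute constant for all $g$ and $r$.

\begin{corollary}
For $r\geq 1$ and $g\geq 2r+1$ we have
$$\tfrac{4}{17}\min\Bigl\{\tbinom{r+1}{2},\,g-2\Bigr\}\ \leq\
\codim(\cS_g^r,\cS_g)\ \leq\ \min\Bigl\{\tbinom{r+1}{2},\,g-2\Bigr\}.$$
\end{corollary}

The singularities of $\cS_g^r$ are governed by the Gaussian map
$$\psi_L:\wedge^2H^0(L)\to H^0(K_C^2),\qquad s\wedge s'\mapsto s\,ds'-s'\,ds$$
(Nagaraj \cite{N}). Farkas proved that on a general curve the Gaussian map of
every line bundle of degree at most $g+2$ is injective \cite[Theorem 1.3]{F}.
A theta-characteristic with two sections exists only on a special curve, so for
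Theorem \ref{main}(2) we need injectivity far from the general point of $\cM_g$.

\begin{theorem}\label{gauss}
Every component of the locus of $(C,L)\in\cS_g$ for which $\psi_L$ is not
injective has codimension greater than $12g/55$.
\end{theorem}

Here too the order of growth is optimal, since for $g\geq 7$ this locus
contains a hyperelliptic family of codimension $g-2$. We do not obtain the best
constants. We expect the hyperelliptic examples to be extremal, and we leave
this open as Conjecture \ref{conj}.

The induction in \cite{F} smooths a chosen singular curve. To treat an unknown
component we have to degenerate it instead. After describing local equations in
Section 2, we show in Section 3, using Harer stability, that any subvariety of
codimension $c$ has in its closure an irreducible curve with $g-3c-1$ nodes. The
number of sections may jump considerably in this limit. The main step, carried
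out in Section 4, is to prove that smoothing the nodes nevertheless imposes the
expected number of conditions, at a cost which is only linear in the jump.
Theorem \ref{gauss} is proved in Section 5 and Theorem \ref{main}(2) in
Section 6.

\section{Local equations for the spin loci}

In this section we describe $\cS_g^r$ near certain boundary points of Cornalba's
compactification $\Sbar_g$ (see \cite{Co}).

We call a stable spin curve an \emph{NS curve} (for Neveu--Schwarz) if all nodes
of its stable model $X$ are blown up. It is determined by $X$ together with a
theta-characteristic $L$ on the possibly disconnected normalization
$\widetilde X$. Its space of sections is $V=H^0(\widetilde X,L)$. Smooth spin
curves are included. Let $u_i,v_i\in\widetilde X$, for $1\leq i\leq k$, be the
points over the nodes. A chart of $\Sbar_g$ at this point is
$B=B_0\times\Delta^k$, where $B_0$ is the deformation space of the pointed curve
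$\widetilde X$ and the $i$-th node is smoothed by $z_iw_i=t_i^2$. We write
$(X_b,L_b)$ for the spin curve over $b\in B$. An element of $\wedge^2V$ is
regarded as a section of $L\boxtimes L$ by the rule
$(s\wedge s')(u,v)=s(u)s'(v)-s'(u)s(v)$.

The next lemma combines Mumford's construction \cite{M1} with Nagaraj's
computation \cite{N} and its analogue at a node.

\begin{lemma}\label{local}
After shrinking $B$, there is a holomorphic map $\varphi:B\to\wedge^2V^\vee$ with
$\varphi(0)=0$, together with identifications $\Ker\varphi(b)=H^0(X_b,L_b)$.
For $\omega\in\wedge^2\Ker\varphi(b)$ the covector
$\langle d\varphi(b),\omega\rangle$ is given as follows, up to non-zero constant
factors.
\begin{enumerate}
\item If $X_b$ is smooth, it equals $\psi_{L_b}(\omega)$.
\item If $b\in B_0$, its restriction to $B_0$ is the Gaussian of $\omega$ on the
normalization, and its value on $\partial/\partial t_i$ is $\omega(u_i,v_i)$.
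\end{enumerate}
If $\widetilde X$ is connected of genus at least $2$, we may assume that
$\varphi|_{B_0}$ does not depend on the marked points.
\end{lemma}

\begin{proof}
Let $f$ be the family over $B$ and $\cL$ its spin bundle. Take a relative divisor
$D$ away from the nodes, of large degree on each component of $\widetilde X$,
with $\deg D\equiv\dim V\bmod 2$. The sum of the residues along $D$ defines a
non-degenerate quadratic form on $f_*(\cL(D)/\cL(-D))$. The subbundles
$W_1=f_*\cL(D)$ and $W_2=f_*(\cL/\cL(-D))$ are maximal isotropic, and their
fibres at $b$ meet in $H^0(X_b,L_b)$. By the parity condition they have a common
isotropic complement. Hence $W_1$ is the graph of an alternating form on $W_2$,
whose kernel at $b$ is $H^0(X_b,L_b)$. We obtain $\varphi$ by splitting off a
non-degenerate summand complementary to $V$. For the last assertion, pull back
all these choices from the deformation space of the unpointed curve.

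Let $s,s'\in\Ker\varphi(b)$ and extend $s$ to a local section $\tilde s$ of
$W_1$. The derivative of $\varphi(s,s')$ along a tangent vector $\xi$ is
$\pm\Res_D(s'\cdot\xi\tilde s)$. Suppose first that $\xi$ is given by regluing
along a circle with the vector field $a(z)\partial_z$. Then $\xi\tilde s$ jumps
across the circle by $a\,\partial_zs+\frac12 s\,\partial_za$. The residue theorem
gives $\pm\frac12\oint a\,(s\,\partial_zs'-s'\partial_zs)\,dz$, which proves (1)
and the first half of (2).

On the neck $zw=t^2$ a section has the form $p(z)\sqrt{dz}+q(w)\sqrt{dw}$ with
$p,q$ holomorphic, where
$$\sqrt{dw}=\sqrt{-1}\,tz^{-1}\sqrt{dz},\qquad
\sqrt{dz}=-\sqrt{-1}\,tw^{-1}\sqrt{dw}.$$
So at $t=0$ the section $\partial\tilde s/\partial t$ has simple poles at $u$ and
$v$, with residues $\sqrt{-1}\,s(v)$ and $-\sqrt{-1}\,s(u)$. The residue theorem
now gives $\pm\sqrt{-1}\,(s\wedge s')(u,v)$.
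\end{proof}

Suppose that $\widetilde X=C$ is connected of genus at least $2$. We then use
coordinates $(x,u,v,t)$ on $B$, where $x$ deforms $C$ and $(u,v)$ moves the $2k$
points. Let $\ev(p)\in V^\vee$ denote evaluation at $p\in C$ in a local
trivialization of $L$. After rescaling the $t_i$ we have
\begin{equation}\label{expansion}
\begin{gathered}
\varphi=\varphi_0(x)+\sum_{i=1}^k t_i\,\varphi_i(x,u,v)+O(|t|^2),\\
\varphi_0(0)=0,\qquad \varphi_i(0,u,v)=\ev(u_i)\wedge\ev(v_i).
\end{gathered}
\end{equation}

For $n\leq\dim V$ with $n\equiv\dim V\bmod 2$, the forms of corank at least $n$
form an irreducible, normal, Cohen--Macaulay variety
$P_n\subset\wedge^2V^\vee$ of codimension $\binom n2$ (see \cite{KL}). We give
$\cS_g^r$ its usual scheme structure, which is locally $\varphi^{-1}(P_{r+1})$.

For a subvariety $Y\subset\cS_g$ with general point $(C,L)$ we put
$$c(Y)=\codim(Y,\cS_g),\qquad n(Y)=h^0(L),\qquad e(Y)=\dim\Ker\psi_L .$$
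The following estimate contains Teixidor's bound.

\begin{lemma}\label{linear}
If $n=n(Y)\geq 2$, then $c(Y)\geq\binom n2-e(Y)\geq 2n-3$. In particular
$e(Y)\leq\binom{n-2}{2}$. If $e(Y)>0$, then $n\geq 4$ and $c(Y)\geq 5$.
\end{lemma}

\begin{proof}
Near a general point of $Y$ the map $\varphi$ vanishes on $Y$. By Lemma
\ref{local} the image of $\psi_L$ is therefore conormal to $Y$. The kernel of
$\psi_L$ contains no non-zero decomposable tensor, and the decomposable tensors
form a cone of dimension $2n-3$.
\end{proof}

\section{Nodal limits of subvarieties of small codimension}

Here we show that a subvariety of $\cS_g$ of small codimension degenerates to an
irreducible NS curve with many nodes. The argument is topological, and it needs
the class of the subvariety to be non-zero on the open moduli space.

\begin{lemma}\label{class}
If $Z\subset\cM_g$ is a subvariety of codimension $c\leq g-3$, then $[Z]\neq 0$
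in $H^{2c}(\cM_g,\QQ)$.
\end{lemma}

\begin{proof}
As observed by Faber \cite{Fa}, the class $\lambda_g\lambda_{g-1}$ pulls back to
zero on the normalization of every boundary divisor of $\overline{\cM}_g$. If
$[Z]=0$, then $[\overline Z]$ is a sum of classes pushed forward from these
normalizations \cite[8.2.8]{D}. It is thus enough to prove that
\begin{equation}\label{positive}
\int_{\overline Z}\lambda_g\lambda_{g-1}\lambda_1^{g-2-c}>0.
\end{equation}
Chern numbers of the Hodge bundle on $\overline Z$ are the integrals over $Z$ of
the corresponding forms of the Hodge metric (\cite{M2}, \cite[Theorem 5.20]{K}).

Let $C$ be a general point of $Z$. It is not hyperelliptic, because
$\dim Z>2g-1$. Put $E=H^0(K_C)$. For $\alpha\in E$ let $\theta_\alpha$ be the
semipositive $(1,1)$-form on $T_CZ$ given by $\xi\mapsto\|\xi\cdot\alpha\|^2$,
where $\xi\cdot\alpha\in H^1(\mathcal O_C)$. By Griffiths' formula this is the
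curvature of the Hodge bundle evaluated on $\alpha$. By Mumford's relation the
$j$-th Segre form represents $\lambda_j$, and this form is a positive multiple of
the average of $\theta_\alpha^j$ over the unit sphere of $E$. For $j=1$ it is
positive definite, by Max Noether's theorem. So \eqref{positive} follows once we
find $\alpha,\beta$ with $\theta_\alpha^g\wedge\theta_\beta^{g-1}\neq 0$.

Let $Q\subset H^0(K_C^2)$ be the conormal space of $Z$, of dimension $c$.
Multiplication $\PP E\times\PP E\to\PP H^0(K_C^2)$ is a finite morphism. The
preimage of $\PP Q$ thus has dimension at most $c-1$, and $Q\cap\alpha E=0$ for
general $\alpha$. By the general position theorem, a section in
$E\setminus\CC\alpha$ vanishes at no more than $g-2$ of the $2g-2$ zeros of
$\alpha$. Hence multiplication also defines a finite morphism
$$\PP(E/\CC\alpha)\times\PP(E/\CC\alpha)\to\PP\bigl(H^0(K_C^2)/\alpha E\bigr).$$
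Since $c-1<g-2$, for general $\beta$ the $(2g-1)$-dimensional space
$\alpha E+\beta E$ meets $Q$ only in $0$. This means that $\theta_\alpha$ has
rank $g$ and that $\theta_\beta$ has rank $g-1$ on the kernel of
$\theta_\alpha$, as required.
\end{proof}

Let $\Gamma_{h,1}$ be the mapping class group of a surface of genus $h$ with one
boundary circle, and $\Gamma_g$ that of a closed surface of genus $g$. We use
Harer's stability theorem \cite{Hr} in the range due to Boldsen and
Randal-Williams \cite[Theorems 1.1 and 1.2]{W}: \emph{for $g\geq h$, the map
$H_d(\Gamma_{h,1})\to H_d(\Gamma_g)$ is surjective if $3d\leq 2h$.}

\begin{proposition}\label{degenerate}
Let $Y\subset\cS_g$ be a subvariety of codimension $c\geq 1$, and let
$1\leq k\leq g-3c-1$. Then the closure $\overline Y\subset\Sbar_g$ contains an NS
curve with $k$ nodes and connected normalization.
\end{proposition}

\begin{proof}
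Put $h=3c$. Riemann surfaces of genus $h$ with one analytically parametrized
boundary circle are classified by $B\Gamma_{h,1}$. A family of them over a
compact polyhedron $P$ can be sewn to any such surface $T$ of genus $g-h$, which
gives a map $j_T:P\to\cM_g$. By Lemma \ref{class} and Harer stability, we can
choose the family and a class $\zeta\in H_{2c}(P,\QQ)$ so that
$\langle\pi_*[Y],j_{T*}\zeta\rangle\neq 0$.

A spin structure on a sewn surface is a pair of spin structures on the two
pieces. Let $\widetilde P\to P$ be the finite cover parametrizing those on the
moving piece, and let $\tilde\zeta$ be the transfer of $\zeta$. Each spin
structure $\sigma$ on $T$ gives a map $j_{T,\sigma}:\widetilde P\to\cS_g$ and a
number $I(T,\sigma)=\langle[Y],(j_{T,\sigma})_*\tilde\zeta\rangle$. We have
$$\sum_\sigma I(T,\sigma)=\langle\pi_*[Y],j_{T*}\zeta\rangle\neq 0.$$
The pairs $(T,\sigma)$ of a given parity form a connected space, so
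$I(T,\sigma)$ depends only on the parity. For one of the two parities it follows
that $j_{T,\sigma}(\widetilde P)$ meets $Y$ for \emph{every} $(T,\sigma)$.

Since $g-h-k\geq 1$, there is a spin curve of genus $g-h-k$ with that parity.
Remove a disc from it and plumb $k$ pairs of points with parameters
$t_1=\dots=t_k=t$. For $t\neq0$ this gives pairs $(T_t,\sigma_t)$ of the same
parity. As $t\to 0$, the maps $j_{T_t,\sigma_t}$ converge uniformly to a map
$\widetilde P\to\Sbar_g$, whose image consists of NS curves with $k$ nodes and
connected normalization. As $\widetilde P$ is compact, this image meets
$\overline Y$.
\end{proof}

\begin{definition}\label{reduction}
In the situation of Proposition \ref{degenerate}, consider the space of spin
curves of genus $g-k$ with $2k$ distinct marked points, and its gluing map to
$\Sbar_g$. Let $Y^\flat$ be a component of the preimage of $\overline Y$. The
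closure $Y'\subset\cS_{g-k}$ of the image of $Y^\flat$ is called a
\emph{$k$-fold reduction} of $Y$.
\end{definition}

In the chart $B$, the preimage of $\overline Y$ is $\overline Y\cap\{t=0\}$. So
$Y^\flat$ has codimension at most $c(Y)$, and we obtain
\begin{equation}\label{drop}
c(Y')\leq c(Y),\quad\text{with equality only if $Y^\flat$ is the full preimage
of $Y'$.}
\end{equation}
By Lemma \ref{local}, the number $n(Y')-n(Y)$ is even and non-negative.

\section{Sums of secant lines and the dimension theorem}

By \eqref{expansion}, the first order effect of smoothing the nodes is the form
$\sum t_i\ev(u_i)\wedge\ev(v_i)$. In this section we estimate the locus where
this form has small rank, and we deduce Theorem \ref{dim}.

By a \emph{cone} we mean a constructible subset of $\CC^k$ which is stable under
scaling. The dimension of closed cones is upper semicontinuous in families. We
also use the following variant.
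\begin{itemize}
\item[($*$)] Let $R_\eps$, for $\eps>0$, be cones. Let $\Sigma$ be a closed cone
containing $0$ and every limit, as $\eps\to 0$, of unit vectors in $R_\eps$. Then
$\dim R_\eps\leq\dim\Sigma$ for small $\eps$.
\end{itemize}
Indeed, take a linear subspace of codimension $\dim\Sigma$ which meets $\Sigma$
only in $0$. For small $\eps$ it contains no unit vector of $\overline{R_\eps}$.

For $x,y,t\in\CC^k$ and $a,b\geq 0$, consider the $a\times b$ matrix
$$A_{a,b}(t)=\Bigl(\sum_{i=1}^k t_i\,x_i^p\,y_i^q\Bigr)_{0\leq p<a,\ 0\leq q<b}.$$
When all $t_i$ are non-zero and $k\geq a,b$, this matrix computes the cohomology
of a line bundle on the binary curve obtained by gluing two lines along
$x_i\sim y_i$. The next lemma is thus a form of the Brill--Noether theorem for
binary curves, due to Caporaso \cite{Ca} in rank at most $2$ and to He \cite{He}
in general, where ramification conditions are also allowed. We give a direct
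proof of the version we need.

\begin{lemma}\label{ladder}
Let $\ell\geq 0$. Let $(a_j,b_j,\ell_j)$ be finitely many triples of integers with
$0\leq\ell_j\leq\min\{a_j,b_j,\ell\}$, such that the differences $a_j-b_j$ are
distinct. Put $w=\sum_j(\min\{a_j,b_j\}-\ell_j)$. Then for general $x,y\in\CC^k$
the cone
$$R=\{t\in\CC^k:\ \rk A_{a_j,b_j}(t)\leq\ell_j\text{ for all }j\}$$
has dimension at most $\max\{k-w,\ \ell\}$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. We discard the triples
with $\ell_j=\min\{a_j,b_j\}$, and may assume that some triple remains. By
semicontinuity it is enough to find one good choice of $x,y$. Take $(x_i,y_i)$
general for $i<k$, fix an integer $d>\max a_j$, and put $x_k=\eps^{-1}$ and
$y_k=\eps^{-d}$. Denote the resulting cone by $R_\eps$.

Write $t=(t',t_k)$. Let $R'_\eps\subset\CC^{k-1}$ be the projection of $R_\eps$,
and let $R''_\eps$ be the set of $t'$ with $\{t'\}\times\CC\subset R_\eps$. Then
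\begin{equation}\label{twocones}
\dim R_\eps\leq\max\{\dim R'_\eps,\ \dim R''_\eps+1\}.
\end{equation}
Consider a sequence of points $(t',t_k)\in R_\eps$, with $\eps\to 0$, such that
$t'$ converges to a unit vector $t^0$. Denote by $A'$ the matrices formed from
the first $k-1$ points. Then
$$A_{a_j,b_j}(t)=A'_{a_j,b_j}(t')+\tau_j\,\xi_j\eta_j^{T},\qquad
\tau_j=t_k\,x_k^{a_j-1}y_k^{b_j-1},$$
where $\xi_j$ and $\eta_j$ converge to the last vectors of the standard bases.
Passing to a subsequence, we assume that each $\tau_j$ converges in $\PP^1$.
There are three cases.
\begin{itemize}
\item[(a)] If $\tau_j\to 0$, then $\rk A'_{a_j,b_j}(t^0)\leq\ell_j$.
\item[(b)] If $\tau_j\to\infty$, then $\rk A'_{a_j-1,b_j-1}(t^0)\leq\ell_j-1$. To
see this, change bases by matrices tending to the identity, so that $\xi_j$ and
$\eta_j$ become the last basis vectors. Then take the Schur complement of the
corner entry.
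\item[(c)] If $\tau_j$ has a limit in $\CC^*$, then
$\rk A'_{a_j-1,b_j-1}(t^0)\leq\ell_j$, as we see by deleting the last row and
column.
\end{itemize}
The ratio of two different $\tau_j$ is a non-zero power of $\eps$, so case (c)
occurs for at most one $j$. In all cases $a_j-b_j$ is unchanged. The contribution
of the triple to $w$ is unchanged in cases (a) and (b), and drops by one in case
(c). Thus $t^0$ lies in one of finitely many cones in $\CC^{k-1}$ of the kind
under consideration, each with weight at least $w-1$. By induction and ($*$), we
get $\dim R'_\eps\leq\max\{k-w,\ell\}$ for small $\eps$.

If some $\ell_j$ is zero, then $R''_\eps$ is empty. Otherwise, for a sequence of
points $t'\in R''_\eps$ we can choose $t_k$ so large that case (b) holds for all
$j$. Induction and ($*$) then give $\dim R''_\eps\leq\max\{k-1-w,\ell-1\}$. We
conclude by \eqref{twocones}.
\end{proof}

Now let $C$ be a smooth connected curve, $L$ a line bundle on $C$, and
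$V\subset H^0(L)$ a subspace of dimension $m=n+2\ell$, with $n\geq 2$ and
$\ell\geq 0$. Put
$$M(u,v,t)=\sum_{i=1}^k t_i\,\ev(u_i)\wedge\ev(v_i)\ \in\ \wedge^2V^\vee .$$
Changing the local trivializations of $L$ only rescales the $t_i$.

\begin{lemma}\label{generalpoints}
For general $(u,v)\in(C\times C)^k$, the cone
$\{t\in\CC^k:\rk M(u,v,t)\leq 2\ell\}$ has dimension at most
$\max\{k-\binom n2,\ \ell\}$.
\end{lemma}

\begin{proof}
At a general point of $C$, with local coordinate $z$, the space $V$ has a basis
$z^p+O(z^{p+1})$ with $0\leq p<m$. Let all the points approach $z=0$ at the same
rate, and rescale this basis. By semicontinuity we are reduced to finding one
good configuration when $\ev(z)=(1,z,\dots,z^{m-1})$.

Take $x,y\in\CC^k$ general, and put $u_i=\eps x_i$ and $v_i=(\eps y_i)^{-1}$. Up to
scalars, the $p$-th coordinates of $\ev(u_i)$ and $\ev(v_i)$ are $(\eps x_i)^p$
and $(\eps y_i)^{m-1-p}$. Let $M_\eps(t)$ be the matrix formed from these
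vectors, and let $R_\eps$ be the cone where its rank is at most $2\ell$.

Fix $0<a<m$. Multiply the $p$-th row and the $p$-th column of $M_\eps(t)$ by
$\eps^{|p-a+1/2|}$, and divide the matrix by $\eps^{m-1}$. As $\eps\to 0$, only
the coordinates $p<a$ of $\ev(u_i)$ and the coordinates $p\geq a$ of $\ev(v_i)$
survive. After reversing the order of the latter, the limit is
$$\begin{pmatrix}0&A_{a,m-a}(t)\\-A_{a,m-a}(t)^T&0\end{pmatrix}.$$
The cones $R_\eps$ do not depend on $a$. Hence a limit $t$ of unit vectors in
$R_\eps$ satisfies $\rk A_{a,m-a}(t)\leq\ell$ for all $a$ at once. Consequently
$\rk A_{a,b}(t)\leq\ell$ whenever $a+b\leq m$.

We apply Lemma \ref{ladder} to the triples $(a,b,\ell)$ with $a,b>\ell$ and
$a+b\in\{m-1,m\}$. The differences $a-b$ are distinct, and
$$w=\Bigl\lfloor\frac{n^2}{4}\Bigr\rfloor+
\Bigl\lfloor\frac{(n-1)^2}{4}\Bigr\rfloor=\binom n2 .$$
The result follows from ($*$).
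\end{proof}

The nodes provided by Proposition \ref{degenerate} need not be general, so we
also have to let the points vary.

\begin{proposition}\label{secants}
Every component of the locus $\{(u,v,t):\rk M(u,v,t)\leq 2\ell\}$ has codimension
at least $\min\{\binom n2,\ k-\ell\}$.
\end{proposition}

\begin{proof}
Let $R$ be a component. Let $c_1$ be the codimension of its image in
$(C\times C)^k$, and $c_2$ the codimension in $\CC^k$ of its general fibre. Let
$F$ be the set of $i$ such that the image of $R$ in the first $i$ factors has
dimension two more than its image in the first $i-1$ factors. Then
$|F|\geq k-c_1$, and $R$ dominates $(C\times C)^F$.

The general fibre of $R$ is a closed cone, so it meets the coordinate subspace
$\CC^F$ in dimension at least $|F|-c_2$. On this subspace $M$ involves only the
pairs indexed by $F$, and these are general. Lemma \ref{generalpoints} gives
$|F|-c_2\leq\max\{|F|-\binom n2,\ell\}$. Therefore $c_2\geq\binom n2$ or
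$c_1+c_2\geq k-\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
Put $n=n(Y)$ and assume that $\binom n2>c$. By Lemma \ref{linear} we have
$n\geq 4$ and $c\geq 5$. Let $k=g-3c-1$, which is positive, and let $Y'$ be a
$k$-fold reduction of $Y$. Write $m=n(Y')=n+2\ell$. Lemma \ref{linear} and
\eqref{drop} give $2m-3\leq c$, whence $\ell\leq(c-5)/4$.

We work in the chart $B$ centred at a general point of $Y^\flat$. On
$\overline Y$ we have $\rk\varphi\leq 2\ell$, and $\overline Y\cap\{x=0\}$ has
dimension at least $3k-c$ at the centre. By \eqref{expansion}, the maps
$\delta^{-1}\varphi(0,u,v,\delta t)$ extend holomorphically to $\delta=0$, with
value $M(u,v,t)$. For $\delta\neq 0$ the locus where their rank is at most
$2\ell$ has dimension at least $3k-c$ at the centre. By semicontinuity of the
fibre dimension, the same holds for $M$.

Proposition \ref{secants} now yields $c\geq\min\{\binom n2,k-\ell\}$, and so
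$c\geq k-\ell$. Thus
$$g=3c+1+k\leq 4c+1+\frac{c-5}{4}<\frac{17c}{4},$$
contrary to the hypothesis.
\end{proof}

Theorem \ref{main}(1) follows at once. A component of $\cS_g^r$ has codimension
$c\leq\binom{r+1}{2}\leq 4g/17$ by Harris' bound, and Theorem \ref{dim} gives
$\binom{r+1}{2}\leq c$.

\section{Gaussian maps on special curves}

We prove Theorem \ref{gauss} by acquiring one node at a time. Each step either
lowers the codimension or enlarges the kernel of the Gaussian map, while Theorem
\ref{dim} limits the size of that kernel.

\begin{lemma}\label{step}
Let $Y'$ be a $1$-fold reduction of $Y$, and assume that $e(Y)>0$. Then
$e(Y')\geq e(Y)$. If $c(Y')=c(Y)$, then $e(Y')\geq e(Y)+2$, and equality is
possible only if $e(Y')\leq n(Y')$.
\end{lemma}

\begin{proof}
Work in the chart $B$ centred at a general point $(C,L,u,v)$ of $Y^\flat$, and
take a sequence of points $b\in Y$ tending to the centre. By Lemma
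\ref{local}(1), for each $b$ there is a subspace of $\wedge^2V$ of dimension
$e(Y)$ which is annihilated by $d\varphi(b)$. In particular it is annihilated by
$$\partial_x\varphi,\qquad\partial_t\varphi,\qquad
t^{-1}\partial_u\varphi,\qquad t^{-1}\partial_v\varphi,$$
and all of these are holomorphic on $B$ by \eqref{expansion}. Let $K$ be a limit
of these subspaces. By Lemma \ref{local}(2) and \eqref{expansion}, we have
$K\subset\Ker\psi_L$, and every element of $K$ vanishes to order at least two at
$(u,v)\in C\times C$. This proves the first claim.

Assume that $c(Y')=c(Y)$. By \eqref{drop}, the point $(u,v)$ is general in
$C\times C$. Vanishing to order two there imposes $1+d$ conditions on
$\Ker\psi_L$, where $d$ is the dimension of the image of the rational map
$\Phi:C\times C\dashrightarrow\PP^{e(Y')-1}$ defined by this linear system. Thus
$e(Y')\geq e(Y)+1+d$. In particular $e(Y')\geq 2$, and so $d\geq 1$.

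Suppose that $d=1$. The map $\Phi$ is non-constant and invariant under
exchanging the factors, so it is non-constant on a general fibre
$\{p\}\times C$. This fibre therefore dominates the image of $\Phi$. Restriction
to it embeds $\Ker\psi_L$ in $H^0(L)$, and $e(Y')\leq n(Y')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Suppose that $Y\subset\cS_g$ is a subvariety with $e(Y)>0$ and
$c=c(Y)\leq 12g/55$. Then $g-17c/4\geq c/3$. Put $Y_0=Y$, and let
$Y_{i+1}\subset\cS_{g-i-1}$ be a $1$-fold reduction of $Y_i$. Call a step
\emph{free} if it preserves the codimension. We stop after $\lfloor c/3\rfloor$
free steps.

We first check that this can be carried out. A free step lowers the number
$g-i-17c(Y_i)/4$ by one, and any other step raises it. So this number stays
non-negative. By Lemmas \ref{step} and \ref{linear} we always have $e(Y_i)>0$,
$n(Y_i)\geq4$ and $c(Y_i)\geq 5$. Hence $g-i\geq 3c(Y_i)+2$, and Proposition
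\ref{degenerate} provides the next reduction. Fewer than $c$ steps can lower the
codimension, so the required number of free steps is reached.

Let $\nu$ be the largest of the numbers $n(Y_i)$. Theorem \ref{dim} applies to
every $Y_i$ and gives $\binom\nu2\leq c$. By Lemma \ref{step}, a free step raises
$e$ by at least $3$, unless it raises $e$ by $2$ to a value at most $\nu$. The
latter happens at most $(\nu-1)/2$ times. For the last subvariety $Y_i$, Lemma
\ref{linear} then gives
$$1+3\Bigl\lfloor\frac c3\Bigr\rfloor-\frac{\nu-1}{2}\ \leq\ e(Y_i)\ \leq\
\binom{\nu-2}{2}\ \leq\ c-2\nu+3 .$$
Since $3\lfloor c/3\rfloor\geq c-2$, this forces $3\nu\leq 7$, whereas
$\nu\geq 4$.
\end{proof}

\section{Normality and irreducibility}

In this section we complete the proof of Theorem \ref{main}. We write $n=r+1$ and
$N=\binom n2$.

\begin{proposition}\label{normal}
If $12g\geq 55N$, then $\cS_g^r$ is Cohen--Macaulay of pure codimension $N$, and
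at the general point of each component $h^0(L)=n$ and $\psi_L$ is injective. If
$12g\geq 55(N+1)$, then $\cS_g^r$ is normal.
\end{proposition}

\begin{proof}
By Theorem \ref{main}(1), $\cS_g^r$ is locally a preimage of $P_n$ of the expected
codimension, and so it is Cohen--Macaulay. The assertion about general points
follows from Theorems \ref{dim} and \ref{gauss}. By Lemma \ref{local}, $\cS_g^r$
is smooth wherever $h^0(L)=n$ and $\psi_L$ is injective. If $12g\geq 55(N+1)$,
the same two theorems show that these conditions fail only in codimension at
least $N+2$ in $\cS_g$. Serre's criterion gives normality.
\end{proof}

For irreducibility we move two of the sections to a hyperelliptic curve of genus
$3$ and argue by induction on $r$. We denote the even component of $\cS_g$ by
$\cS_g^{-1}$. The odd component is $\cS_g^0$. Both are irreducible, and they
start the induction.

\begin{proposition}\label{irreducible}
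If $r\geq 1$ and $g\geq\frac{55}{12}N+2r+4$, then $\cS_g^r$ is irreducible.
\end{proposition}

\begin{proof}
Put $h=2n+2$ and $g'=g-h$, so that $12g'\geq 55N$. We have
$N-\binom{r-1}{2}=2r-1$ and $\frac{55}{12}(2r-1)\geq 2r$. Hence $\cS_{g'}^{r-2}$
is irreducible by induction.

Let $Z$ be a component of $\cS_g^r$, and let $Z'\subset\cS_{g'}^r$ be an $h$-fold
reduction of $Z$. By Proposition \ref{normal} and \eqref{drop}, $Z'$ is a
component of $\cS_{g'}^r$ and $c(Z')=c(Z)=N$. Fix a general point $(C,L)\in Z'$.
Then $h^0(L)=n$ and $\psi_L$ is injective.

Let $\cF$ be the set of NS curves of genus $g$ whose normalization consists of
$(C,L)$ and possibly other components, the latter carrying no sections. At a
point of $\cF$ the map $\varphi|_{B_0}$ is a submersion, by Lemma \ref{local}.
Hence $\varphi^{-1}(0)$ is smooth and is not contained in the boundary. So each
point of $\cF$ lies in the closure of exactly one component of $\cS_g^r$, and
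this component is constant along connected families in $\cF$. Consider the
following irreducible families in $\cF$:
\begin{enumerate}
\item[(i)] $C$ with $h$ pairs of points identified;
\item[(ii)] $C$ joined at $2n$ points to an ineffective spin curve of genus $3$;
\item[(iii)] $C$ joined at one point to an ineffective spin curve of genus $h$.
\end{enumerate}
In (i) or (ii), let all the marked points of $C$ come together. The limit is a
curve in $\cF$ with a new rational component, which carries $\mathcal O(-1)$.
Smoothing all its nodes except the one on $C$ gives curves of type (iii). The
three families therefore lie in the closure of the same component. By
\eqref{drop}, the family (i) lies in $\overline Z$, and hence so does (ii).

Fix a hyperelliptic curve $H$ of genus $3$, with its $\mathfrak g^1_2$ as
theta-characteristic $L_H$. Let $\cG$ be the family of NS curves obtained by
joining $(H,L_H)$ at $2n$ points to a member of $\cS_{g'}^{r-2}$. It is
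irreducible and does not depend on $Z$. Let $X\in\cG$ be obtained by joining $C$
and $H$ at $2n$ general pairs of points. Then $X$ is a limit of curves of type
(ii), so $X\in\overline Z$.

At $X$ we have
$$\wedge^2V=\wedge^2H^0(L)\ \oplus\ \bigl(H^0(L)\otimes H^0(L_H)\bigr)\ \oplus\
\wedge^2H^0(L_H).$$
The Gaussian maps are injective on the outer summands. Evaluation at the $2n$
nodes is injective on the middle summand, which has dimension $2n$. By Lemma
\ref{local}, $\varphi$ is a submersion at $X$. The germ $\varphi^{-1}(P_n)$ is
then normal, hence irreducible, and it coincides with the germ of $\overline Z$.

This has two consequences. First, $Z$ is the only component of $\cS_g^r$ whose
closure contains $X$. Second, every member of $\cG$ has at least $n$ sections, so
$\overline Z$ contains a neighbourhood of $X$ in $\cG$, and therefore all of
$\cG$. The second conclusion holds for every component of $\cS_g^r$. The closure
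of every component thus contains $X$, and every component equals $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
The hypothesis implies $12g\geq 55(N+1)$, so Propositions \ref{normal} and
\ref{irreducible} apply. It also implies $g\geq\binom{r+2}{2}$. In that range,
for $r\geq 3$, some component of $\cS_g^r$ has a general point with $L$ very
ample, by \cite[Theorem 3.3]{B1} and \cite[Proposition 2.4 and Remark 2.5]{F}.
This component is all of $\cS_g^r$.
\end{proof}

The hyperelliptic examples suggest the following sharp form of our results.

\begin{conjecture}\label{conj}
The locus in $\cS_g$ where $\psi_L$ is not injective has codimension at least
$g-2$. In particular, $\cS_g^r$ has pure codimension $\binom{r+1}{2}$ for all
$g\geq\binom{r+1}{2}+2$.
\end{conjecture}

Our method does not reach this. In the constant $\frac{17}{4}=3+1+\frac14$, the
term $1$ is the one predicted by the conjecture. The term $3$ is the genus needed
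for Harer stability, and the term $\frac14$ accounts for the jump of $h^0$ in the
limit.

\end{document}
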